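\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\fdim}{\dim_{\mathbf{F}}}
\newcommand{\sdim}{\dim_{\mathbf{S}}}
\newcommand{\smax}{s_{\max}}
\DeclareMathOperator{\ord}{ord}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The Fourier Dimension of a Nearly Salem Submanifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth $m$-dimensional submanifold of Euclidean space has Fourier dimension greater than $m-1$ if and only if, at some point, all its normal phases have simple (ADE) singularities. Its Fourier dimension is then exactly $m-1+2/h$, where $h$ is a Coxeter number. We deduce that Fourier dimension at least $m-1/3$ is possible precisely in codimension at most $\rho(\lceil m/2\rceil)+1$, where $\rho$ is the Radon--Hurwitz function, and we find the corresponding threshold for $m-1$ up to an additive constant. The method also computes the Fourier dimension of every smooth curve and surface, and shows that smooth densities determine it. In every higher dimension this fails, and the Fourier dimensions of smooth manifolds fill an interval.
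\end{abstract}

\maketitle

\section{Introduction}

Say that a non-zero, finite, non-negative Borel measure $\mu$ on $\RR^d$ \emph{has decay $s$} if $|\widehat\mu(\zeta)|\lesssim\langle\zeta\rangle^{-s/2}$. The \emph{Fourier dimension} $\fdim(S)$ of a set $S$ is the supremum of the $s\in[0,d]$ such that $S$ carries a measure with decay $s$, and $S$ is \emph{Salem} if this equals its Hausdorff dimension. Throughout, $M$ is an embedded $C^\infty$ submanifold of $\RR^d$, of dimension $m\ge1$ and codimension $k\ge1$. We write $\sdim(M)$ for the same supremum taken over smooth, compactly supported densities on $M$. The \emph{normal phases} of $M$ at $z_0$ are the germs at $z_0$ of the functions $z\mapsto\zeta\cdot(z-z_0)$ on $M$, where $0\ne\zeta\in(T_{z_0}M)^\perp$.

Stationary phase gives good control of $\sdim(M)$, but an upper bound for $\fdim(M)$ must account for arbitrary measures. Exact values were found for the light cone by Fraser, Harris and Kroon \cite{FHK}, for hypersurfaces of constant rank by Zhu \cite{Zhu}, and for quadratic manifolds by Cao, Li, Miao and Pang \cite{CLMP}. Fraser \cite{Fraser} gave upper bounds in general codimension. The work closest to ours is that of Denson \cite{Denson}, who proved that $M$ is Salem if and only if all normal phases at some point are non-degenerate, and that $\fdim(M)\le m-1/3$ otherwise.

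Our main result replaces this dichotomy by an exact formula on the whole range $(m-1,m]$. Near a critical point with critical value zero, a smooth function of $n$ variables can be written in suitable coordinates as
\begin{equation}\label{eq:split}
f(u,v)=Q(u)+g(v),\qquad u\in\RR^r,\quad v\in\RR^{n-r},
\end{equation}
where $Q(u)=\sum\pm u_i^2$ and $g(v)=O(|v|^3)$. We call $n-r$ the \emph{corank} and $g$ the \emph{residual}; the latter is unique up to a change of coordinates (see \cite{AGV}). The critical point is \emph{simple} if it is non-degenerate (type $A_1$, with Coxeter number $2$), or if its residual can be put in one of the following forms.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{|c|ccccc|}\hline
\text{Type}&A_j\ (j\ge2)&D_j\ (j\ge4)&E_6&E_7&E_8\\ \hline
g&\pm v^{j+1}&v_1^2v_2\pm v_2^{j-1}&v_1^3\pm v_2^4&v_1^3+v_1v_2^3&v_1^3+v_2^5\\
\text{Coxeter no.}&j+1&2j-2&12&18&30\\ \hline
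\end{array}
\]

\begin{theorem}\label{thm:ADE}
We have $\fdim(M)>m-1$ if and only if there is a point of $M$ at which every normal phase is simple. In that case
\[ \fdim(M)=\sdim(M)=m-1+2/h, \]
where $h$ is the minimum, over all such points, of the largest Coxeter number of a normal phase at the point.
\end{theorem}

\begin{remark}
The only possible Fourier dimensions above $m-1$ are thus $m$, $m-1/3$, $m-1/2$, $m-3/5,\dots$. Denson's theorem is the distinction between $h=2$ and $h\ge3$. His value $2/d$ for nondegenerate curves in $\RR^d$ is the case $m=1$, $h=d$. The role of Coxeter numbers in oscillatory integrals with smooth amplitudes goes back to Arnold \cite{Arnold} and Duistermaat \cite{Duistermaat}. What is new here is the upper bound for all measures, with no assumption on how the singularities vary along $M$.
\end{remark}

Let $\smax(m,k)$ be the supremum of $\fdim(M)$ over all $M$ of dimension $m$ and codimension $k$. If $n$ is an odd multiple of $2^{4a+b}$ with $0\le b\le3$, its \emph{Radon--Hurwitz number} is $\rho(n)=8a+2^b$; we set $\rho(n)=0$ for non-integers. Denson showed that $\smax(m,k)=m$ if $k\le\rho(m/2)+1$, and that $\smax(m,k)\le m-1/3$ otherwise. We determine exactly when this last bound is attained, and show that a logarithmic restriction on the codimension persists down to $m-1$.

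\begin{theorem}\label{thm:codim}\leavevmode
\begin{enumerate}
\item[(a)] If $k\le\rho(\lceil m/2\rceil)+1$, then $\smax(m,k)\ge m-1/3$. Otherwise $\smax(m,k)\le m-1/2$, with equality if $k=3$.
\item[(b)] Let $m\ge2$, and let $2^\nu$ be the largest power of two dividing one of $m-1$, $m$, $m+1$, $m+2$. Then $\smax(m,k)>m-1$ if $k\le2\nu-1$, and $\smax(m,k)\le m-1$ if $k>2\nu+6$.
\end{enumerate}
\end{theorem}

In particular, $\smax(m,k)$ never equals $m-1/3$ when $m$ is even, and $\fdim(M)\le m-1$ whenever $m\ge2$ and $k>2\log_2(m+2)+6$. Figure \ref{fig:table} lists the values for $k\le3$.

\begin{figure}[ht]
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|cccc|}\hline
$m \bmod 4$&$0$&$1$&$2$&$3$\\ \hline
$k=1$&$m$&$m$&$m$&$m$\\
$k=2$&$m$&$m-1/3$&$m$&$m-1/3$\\
$k=3$&$m$&$m-1/2$&$m-1/2$&$m-1/3$\\ \hline
\end{tabular}
\caption{The largest Fourier dimension of an $m$-dimensional submanifold of $\RR^{m+k}$.}\label{fig:table}
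\end{figure}

The stationary sets of a degenerate phase are usually curved, so the flat slabs of \cite{Denson} do not suffice for Theorem \ref{thm:ADE}. Instead we average the Fourier transform of a measure over a smooth family of tangent hyperplanes. This moves the singularity into the parameter of the family, where we integrate against Lebesgue measure and may change coordinates freely. The averaging is related to the smoothing arguments of \cite{CLMP,FHK,Zhu}, but it requires no symmetry of $M$.

The same argument gives a second formula. For a critical point \eqref{eq:split} of corank at most two, put
\[ \sigma(f)=r+2\beta(g), \]
where $\beta(g)$ is the reciprocal of Varchenko's height, recalled in Section \ref{sec:weights}.

\begin{theorem}\label{thm:surface}
Suppose all normal phases of $M$ have corank at most two, as is automatic when $m\le2$. Then
\[ \fdim(M)=\sdim(M)=\sup_{z\in M}\ \inf\{\sigma(f):f\text{ is a normal phase at }z\}. \]
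\end{theorem}

One would like such a formula for every manifold, and it is conjectured in \cite[Section 3]{Denson} that smooth densities always give the optimal decay. Our last result shows that the equality $\fdim=\sdim$ holds for all smooth $m$-dimensional manifolds exactly when $m\le2$.

\begin{theorem}\label{thm:interval}
There is $s_1>1$ such that for each $m\ge3$ and each $s\in(1,s_1)$, some smooth $m$-dimensional submanifold $M$ of Euclidean space has $\fdim(M)=s$ and $\sdim(M)\le1$.
\end{theorem}

Thus smooth manifolds can have irrational Fourier dimension. The case $m=3$ also shows that the equality $\fdim=\sdim$ extends neither to corank three, nor to the range $\fdim(M)>m-2$. We do not know where between $m-2$ and $m-1$ it first fails, nor the exact threshold in Theorem \ref{thm:codim}(b).

\section{Weights and Simple Singularities}\label{sec:weights}

We use three standard facts about a measure $\mu$ with decay $s$ (see \cite{Mattila}). First, $|\widehat{\chi\mu}(\zeta)|\lesssim\langle\zeta\rangle^{-s/2}$ uniformly for $\chi$ in a bounded subset of $C_c^\infty$. Second, $\mu$ vanishes on submanifolds of dimension less than $\min(s,d)$. Third, if $d=1$ and $s<2$, then
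\begin{equation}\label{eq:esseen}
\mu([-\delta,\delta])\lesssim\delta\int_{|\lambda|\le1/\delta}|\widehat\mu(\lambda)|\,d\lambda\lesssim\delta^{s/2}.
\end{equation}
The facts we use about semialgebraic sets can be found in \cite{BCR}.

Let $g$ be a smooth germ at $0\in\RR^c$ with $g(0)=0$. A weight $w\in(0,\infty)^c$ is \emph{admissible} if $w\cdot\alpha\ge1$ for each monomial $v^\alpha$ in the Taylor series of $g$. Let $\beta(g)$ be the infimum of $|w|=\sum w_i$ over all local coordinate systems and all admissible weights, with $\beta=0$ if $c=0$. If $c=1$, then $1/\beta(g)$ is the order of vanishing $\ord g$. If $c=2$, then $1/\beta(g)$ is the height of $g$ in the sense of \cite{Varchenko}.

If $w$ is admissible, then $|g|\lesssim\delta$ on the box
\[ B_w(\delta)=\{v:|v_i|\le\delta^{w_i}\text{ for all }i\} \]
for small $\delta$. For any function with this property, $|g|^{-\theta}$ fails to be integrable near $0$ when $\theta>|w|$.

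\begin{lemma}\label{lem:principal}
Let $c=2$, let $w$ be admissible for $g$, and let $g_w$ be the sum of the Taylor terms with $w\cdot\alpha=1$. If $g_w$ vanishes to order at most $p$ at each point of $\RR^2\setminus\{0\}$, then $\beta(g)\ge\min(|w|,1/p)$.
\end{lemma}
\begin{proof}
As $\delta\to0$, the functions $\delta^{-1}g(\delta^{w_1}v_1,\delta^{w_2}v_2)$ converge smoothly to $g_w$. By the sublevel set form of van der Corput's lemma, if $\theta<1/p$ the integral of $|g|^{-\theta}$ over $B_w(\delta)\setminus B_w(\delta/2)$ is $O(\delta^{|w|-\theta})$. If also $\theta<|w|$, then $|g|^{-\theta}$ is integrable near $0$, which forces $\theta\le\beta(g)$.
\end{proof}

\begin{lemma}\label{lem:coxeter}
Let $f$ be a critical point in $n$ variables of corank at most two. If $f$ is simple with Coxeter number $h$, then $\sigma(f)=n-1+2/h$. Otherwise $\sigma(f)\le n-1$.
\end{lemma}
\begin{proof}
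This is immediate in corank zero or one. The normal forms $D_j$ and $E_j$ are weighted homogeneous with $|w|=1/2+1/h$, and Lemma \ref{lem:principal} applies to them with $p=1$. By Arnold's classification \cite{AGV}, any other residual in two variables admits, in suitable coordinates, one of the weights $(1/4,1/4)$ and $(1/3,1/6)$, or can be written as $v_1^2v_2+O(|v|^K)$ for every $K$. In the last case $(1/2,1/K)$ is admissible. So $\beta\le1/2$ in each case.
\end{proof}

\section{Lower Bounds For The Fourier Dimension}

We need the following consequence of the theorems of Varchenko \cite{Varchenko} and Karpushkin \cite{Karpushkin}. Let $P_0$ be a non-zero real polynomial in two variables with $\ord P_0\ge2$, let $\theta<\beta(P_0)$, and let $\chi$ be smooth and supported close enough to $0$. Then
\begin{equation}\label{eq:karp}
\Big|\int e^{i\lambda P(v)}\chi(v)\,dv\Big|\lesssim\langle\lambda\rangle^{-\theta}
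\end{equation}
uniformly over real polynomials $P$ of bounded degree close enough to $P_0$. Since we can afford a small loss in the exponent, it is easy to pass to smooth phases.

\begin{lemma}\label{lem:stable}
Let $f_p(x)$ be real and smooth in $(x,p)$. Suppose $f_0$ has a critical point of corank at most two at $0$, and let $0<s<\sigma(f_0)$. If $a$ is smooth and supported close enough to $(0,0)$, then uniformly in $p$,
\[ \Big|\int e^{i\lambda f_p(x)}a(x,p)\,dx\Big|\lesssim\langle\lambda\rangle^{-s/2}. \]
\end{lemma}
\begin{proof}
We may assume $\lambda$ is large and positive. By the Morse lemma with parameters, we may write $f_p=Q(u)+g_p(v)$, where $g_0$ is the residual of $f_0$. Integration in $u$ produces $\lambda^{-r/2}$ times an amplitude bounded in $C^\infty$. It remains to gain $\lambda^{-\theta}$ from the integral in $v$, for a given $\theta<\beta(g_0)$. This is trivial if $\beta(g_0)=0$, and follows from van der Corput's lemma in corank one.

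In corank two, fix a large $K$, and let $P_0$ be the Taylor polynomial of $g_0$ of degree $K-1$. Adding $1/K$ to each entry of a weight admissible for $P_0$ gives one admissible for $g_0$, so $\beta(P_0)\ge\beta(g_0)-2/K>\theta+2/K$. Split the amplitude into $O(\lambda^{2/K})$ bump functions at scale $\lambda^{-1/K}$. For each, let $P$ be the Taylor polynomial of $g_p$ of degree $K-1$ at the center of the bump; it is close to $P_0$. The product $\psi$ of the bump with $e^{i\lambda(g_p-P)}$ is a bump function at the same scale. So $\|\widehat\psi\|_{L^1}\lesssim1$, and the part of $\widehat\psi$ in $|\xi|>\lambda^{1/2}$ is negligible. Write $\psi=\psi\chi$, with $\chi=1$ near $0$, and expand $\psi$ as a Fourier integral. Applying \eqref{eq:karp} to the polynomials $P+2\pi\xi\cdot v/\lambda$, we see that each bump contributes $O(\lambda^{-\theta-2/K})$.
\end{proof}

\begin{prop}\label{prop:lower}
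Let $N\subset M$ be a submanifold and $z\in N$. Suppose that for each normal phase $f$ of $M$ at $z$, the restriction $f|_N$ has corank at most two and $\sigma(f|_N)\ge s$. Then $\sdim(M)\ge s$.
\end{prop}
\begin{proof}
Parameterize $M$ near $z$ by $\Phi(x,t)$, with $N=\{t=0\}$. Fix $0<s'<s$ and a unit vector $\zeta_0$. If $a$ has small enough support and $\zeta$ is close to $\zeta_0$, then
\[ \Big|\iint e^{i\lambda\zeta\cdot\Phi(x,t)}a(x,t)\,dx\,dt\Big|\lesssim\langle\lambda\rangle^{-s'/2}. \]
This follows by integration by parts if $\zeta_0$ is not normal to $M$ at $z$, and otherwise from Lemma \ref{lem:stable} with parameters $(\zeta,t)$. The unit sphere is compact, so one non-negative $a$ works for all directions.
\end{proof}

We now construct the examples for Theorem \ref{thm:codim}. Any family of polynomials $f_\eta$ on $\RR^m$, linear in $\eta\in\RR^k$ and vanishing to second order at $0$, can be written as $\eta\cdot\phi$. It is then the family of normal phases of the graph of $\phi$ at the origin. If $f_\eta$ is simple for all $\eta\ne0$, the Coxeter numbers are bounded, because the Milnor number is upper semicontinuous on $S^{k-1}$. If $h$ is the largest of them, Lemma \ref{lem:coxeter} and Proposition \ref{prop:lower} give $\smax(m,k)\ge m-1+2/h$.

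\begin{prop}\label{prop:examples}
We have $\smax(m,3)\ge m-1/2$. Moreover, suppose $n\ge2$ is even and $k\le\rho(n/2)+1$. Then $\smax(m,k)\ge m-1/3$ if $n\in\{m,m+1\}$, and $\smax(m,k)>m-1$ if $n\in\{m-1,m+2\}$.
\end{prop}
\begin{proof}
Among polynomials with terms of degree $2$, $3$ and $4$, those not of type $A_1$, $A_2$ or $A_3$ form a semialgebraic set of codimension at least three. Indeed, either the corank is at least two, or it is one and two coefficients of the residual vanish. A generic linear family avoids this set for all $\eta\in S^2$, which proves the first claim.

By the theorem of Adams, Lax and Phillips \cite{ALP}, there are symmetric $n\times n$ matrices $S_\eta$, linear in $\eta\in\RR^k$ and invertible for $\eta\ne0$. If $n=m$, take $f_\eta(x)=x^tS_\eta x$. If $n=m-1$, take $f_\eta(x,v)=x^tS_\eta x+\sum_i\eta_iv^{i+1}$, which is always of type $A_j$ with $j\le k$.

If $n>m$, let $Q_\eta$ be the upper left $m\times m$ block of $S_\eta$, and let $b_\eta\in\RR^m$ consist of the first $m$ entries of column $m+1$. Put
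\[ f_\eta(x)=x^tQ_\eta x+|x|^2(b_\eta\cdot x). \]
The lower left block of $S_\eta$ is injective on $\ker Q_\eta$. So the corank is at most $n-m$, and if equality holds then $b_\eta$ is not orthogonal to $\ker Q_\eta$. For $n=m+1$, each $f_\eta$ is therefore of type $A_1$ or $A_2$. For $n=m+2$, the phases of corank two are of type $D_4$, since the cubic term has three distinct complex linear factors on the kernel. In this case we add a generic linear family of terms of degrees $4,\dots,k+3$. For each $\eta$ of corank one, the vanishing of the corresponding $k$ coefficients of the residual imposes $k$ independent conditions on the added terms. As $\dim S^{k-1}<k$, generically no residual is flat, and all phases are simple.
\end{proof}

\section{Bounds on the Measure of Degenerate Points}

In this section we show that a measure with decay $s$ gives no mass to the points at which some normal phase is too degenerate. The basic tool is the following averaging lemma.

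\begin{lemma}\label{lem:average}
Let $\mu$ be a measure on $\RR^d$ with decay $s$, and let $A_y$ be a smooth family of non-constant real affine functions on $\RR^d$, with $y$ in an open subset of $\RR^{r+c}$. Let $y(z,u,v)$ be smooth near $(z_0,0,0)\in\RR^d\times\RR^r\times\RR^c$, with invertible derivative in $(u,v)$, and set
\[ G(z,u,v)=A_{y(z,u,v)}(z). \]
Suppose $G(z_0,\cdot,0)$ has a non-degenerate critical point at $0$, and let $\Gamma(z,v)$ be the value of $G(z,\cdot,v)$ at the nearby critical point. If $0<\theta<\min(1,(s-r)/2)$, then $|\Gamma|^{-\theta}$ is integrable against $d\mu(z)\,dv$ near $(z_0,0)$.
\end{lemma}
\begin{proof}
Let $a(z,y)$ be smooth and compactly supported. Integrating first in $z$, we obtain
\begin{equation}\label{eq:avg}
\Big|\iint e^{i\lambda A_y(z)}a(z,y)\,d\mu(z)\,dy\Big|\lesssim\langle\lambda\rangle^{-s/2}.
\end{equation}
The Morse lemma with parameters gives coordinates $(\tilde u,v)$, depending smoothly on $z$, in which $G=Q(\tilde u)+\Gamma(z,v)$. Choose $a$ so that $a\,dy=\chi(\tilde u)\psi(z,v)\,d\tilde u\,dv$, where $\chi$ and $\psi$ are non-negative bump functions equal to one near $0$ and $(z_0,0)$ respectively. The integral in \eqref{eq:avg} then equals
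\[ \int e^{i\lambda Q(\tilde u)}\chi(\tilde u)\,d\tilde u\ \cdot\iint e^{i\lambda\Gamma(z,v)}\psi(z,v)\,d\mu(z)\,dv. \]
For large $|\lambda|$, the first factor has modulus comparable to $|\lambda|^{-r/2}$. So the pushforward of $\psi\,d\mu\,dv$ by $\Gamma$ has decay $s-r$. By \eqref{eq:esseen}, it gives $[-\delta,\delta]$ mass $O(\delta^{\theta'})$ for some $\theta'>\theta$, and the claim follows.
\end{proof}

The degenerate points may form a fractal set, so there need not be a smooth family of degenerate phases over an open set. The next proof constructs a family which is degenerate to infinite order at almost every such point, and this suffices.

\begin{prop}\label{prop:two}
Let $\mu$ have decay $s$, and let $N\subset\RR^d$ be a submanifold of dimension $n\ge s$. Suppose $\mu$ vanishes on every smooth hypersurface of $N$. Then at $\mu$-almost every point of $N$, each normal phase $f$ of $N$ of corank at most two satisfies $\sigma(f)\ge s$.
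\end{prop}
\begin{proof}
We work in a local parameterization $\Phi$ of $N$. A phase with $\sigma(f)<s$ is degenerate, and its residual has $\beta\le2/3$. So in suitable coordinates the residual has a rational admissible weight $w$ with
\begin{equation}\label{eq:w}
|w|<\min(1,(s-r)/2).
\end{equation}
There are countably many choices of $(r,Q,w)$. Fix one, and an integer $K\ge2$ with $K\min_iw_i\ge1$. Let $\mathcal G$ be the span of the monomials $v^\alpha$ with $w\cdot\alpha\ge1$ and $|\alpha|\le K$. Let $E$ be the set of $y$ for which
\begin{equation}\label{eq:jet}
A(\Phi(y+\xi))=Q(u)+g(v)+O(|\xi|^{K+1}),\qquad (u,v)=T(\xi),
\end{equation}
for some non-constant affine function $A$, some $g\in\mathcal G$, and some polynomial map $T$ of degree at most $K$ with $T(0)=0$ and $DT(0)$ invertible. It suffices to show that $\Phi(E)$ is $\mu$-null.

\emph{Choosing a smooth family.} Condition \eqref{eq:jet} is a semialgebraic relation between $(A,g,T)$ and the $K$-jet of $\Phi$ at $y$. By semialgebraic choice and stratification, the jets admitting a solution form finitely many smooth submanifolds of the jet space, on each of which a solution can be chosen smoothly. Extend these choices locally to open subsets of the jet space, and compose with the jet of $\Phi$. This writes $E$ as a countable union of sets $E'$, each with a family $(A_y,g_y,T_y)$ of the required form which is smooth on a neighborhood of $E'$ and satisfies \eqref{eq:jet} for $y\in E'$.

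Let $R(y,\xi)$ be the error term in \eqref{eq:jet} for this family. For $|\alpha|\le K$, the smooth function $y\mapsto\partial_\xi^\alpha R(y,0)$ vanishes on $E'$. At a zero of finite order of a smooth function, one of its derivatives vanishes and has non-zero gradient. Such zeros therefore lie in countably many hypersurfaces. After discarding a null set, we may thus assume that all these functions vanish to infinite order at each $x\in E'$. Then $R(x-\xi,\xi)=O(|\xi|^{K+1})$, so for $x\in E'$ and \emph{all} $y$ near $x$,
\begin{equation}\label{eq:swap}
A_y(\Phi(x))=Q(u)+g_y(v)+O(|x-y|^{K+1}),\qquad (u,v)=T_y(x-y).
\end{equation}

\emph{Averaging.} At $y=x$, the derivative of $T_y(x-y)$ in $y$ is $-DT_x(0)$. So near any $x_0\in E'$ we can solve for $y=y(x,u,v)$, with $y(x,0,0)=x$. Extend $x=\Phi^{-1}(z)$ smoothly to a neighborhood of $z_0=\Phi(x_0)$ in $\RR^d$. By \eqref{eq:swap}, we are in the situation of Lemma \ref{lem:average}. If $z\in\Phi(E')$ is close to $z_0$, then \eqref{eq:swap} and the choice of $K$ give
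\[ |G(z,0,v)|+|\nabla_uG(z,0,v)|\lesssim\delta\quad\text{for }v\in B_w(\delta). \]
The critical point in $u$ is then $O(\delta)$, and so $|\Gamma(z,v)|\lesssim\delta$ on $B_w(\delta)$. Choose $\theta$ strictly between the two sides of \eqref{eq:w}. For each such $z$, the function $|\Gamma(z,\cdot)|^{-\theta}$ is not integrable near $0$. By Lemma \ref{lem:average} and Fubini's theorem, these $z$ form a null set. Countably many such neighborhoods cover $\Phi(E')$.
\end{proof}

In higher corank, flat boxes are enough. The following is a variant of the stationary slab argument of \cite{Denson}.

\begin{prop}\label{prop:three}
Let $\mu$ be a measure on $M$ with decay $s$, and let $N\subset M$ be a submanifold of dimension $n<s+1$. Then at $\mu$-almost every $z\in N$, each normal phase $f$ of $M$ at $z$ has a restriction $f|_N$ of corank at most two.
\end{prop}
\begin{proof}
Suppose $f|_N$ has corank at least three at $z$. Multiplying $\mu$ by a cutoff equal to one near $z$, we may assume $M$ is a graph over $T_zM$. Take orthonormal coordinates $(x',x'',t)$ on $T_zM$, centered at $z$, so that $T_zN=\{t=0\}$ and $x''\in\RR^3$ runs over null directions of the Hessian of $f|_N$. Write $x=(x',x'')$. On $N\cap B(z,\delta)$ we have $|x|\lesssim\delta$ and $|t|\lesssim\delta^2$. Wherever these bounds hold on $M$, we have $f=q(x')+O(\delta^3)$ for a fixed quadratic form $q$.

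Cover this region by $O(\delta^{-(n-3)/2})$ boxes
\[ \Theta=\{|x'-y|\le\delta^{3/2},\ |x''|\le C\delta,\ |t|\le C\delta^2\},\qquad |y|\lesssim\delta. \]
The affine function $A=f-q(y)-\nabla q(y)\cdot(x'-y)$ is $O(\delta^3)$ on the part of $M$ over the double of $\Theta$. Let $\chi\ge\mathbf 1_\Theta$ be a bump function on $T_zM$ adapted to this double, and let $\lambda$ be a small multiple of $\delta^{-3}$. Then
\[ \mu(\Theta)\le2\operatorname{Re}\int e^{i\lambda A}\chi\,d\mu\lesssim\lambda^{-s/2}. \]
For the last step, expand $\chi$ as a Fourier integral: $\|\widehat\chi\|_{L^1}\lesssim1$, and each resulting frequency has normal component of size comparable to $\lambda$. Summing over the boxes,
\[ \mu(N\cap B(z,\delta))\lesssim\delta^{(3s-n+3)/2}=o(\delta^n). \]
By the differentiation theorem for measures, this happens only on a $\mu$-null subset of $N$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:ADE} and \ref{thm:surface}]
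Let $\sigma(M)$ be the supremum of $\inf_f\sigma(f)$ over those points at which all normal phases $f$ have corank at most two, or zero if there are none. By Proposition \ref{prop:lower},
\[ \sigma(M)\le\sdim(M)\le\fdim(M). \]
Given a measure $\mu$ on $M$ with decay $s>0$, let $N\subset M$ be a submanifold of least dimension $n$ with $\mu(N)>0$. Then $s\le n$, and Proposition \ref{prop:two} applies to $N$.

If $s>m-1$, then $n=m$, and Propositions \ref{prop:two} and \ref{prop:three} give $s\le\sigma(M)$. So the three quantities agree as soon as one of them exceeds $m-1$. Theorem \ref{thm:ADE} follows from Lemma \ref{lem:coxeter}, since the Coxeter numbers are bounded at a point where all normal phases are simple, as noted before Proposition \ref{prop:examples}.

Now suppose all normal phases have corank at most two, so that $\sigma(M)\ge m-2$. Whenever $n=m$, Proposition \ref{prop:two} gives $s\le\sigma(M)$. This covers smooth densities, so $\sdim(M)=\sigma(M)$. If $n<m$ and $s>m-2$, then $n<s+1$. In this case Propositions \ref{prop:two} and \ref{prop:three} supply a point of $N$ satisfying the hypothesis of Proposition \ref{prop:lower}, and so $s\le\sdim(M)$. Thus $\fdim(M)=\sigma(M)$.
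\end{proof}

\section{Manifolds of High Codimension Cannot Be Nearly Salem}

By Theorem \ref{thm:ADE}, the upper bounds in Theorem \ref{thm:codim} are statements about a linear family $f_\eta$, $\eta\in\RR^k$, of critical points in $m$ variables. Let $Q_\eta$ be the Hessian of $f_\eta$ and $C_\eta$ its cubic term. The eigenvalues $\lambda_1\le\dots\le\lambda_m$ of $Q_\eta$ are continuous in $\eta$, and
\begin{equation}\label{eq:eig}
\lambda_j(-\eta)=-\lambda_{m+1-j}(\eta).
\end{equation}

We use the computations of Adams \cite{Adams} for the tautological line bundle $L$ on $\RP^{j-1}$. For a positive integer $n$, we have $n(1-L)=0$ in $KO(\RP^{j-1})$ if and only if $j\le\rho(n)$. In complex $K$-theory, $1-L$ has order $2^{\lfloor(j-1)/2\rfloor}$.

\begin{prop}\label{prop:A2}
If $f_\eta$ is of type $A_1$ or $A_2$ for all $\eta\ne0$, then $k\le\rho(\lceil m/2\rceil)+1$.
\end{prop}
\begin{proof}
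The point is that the cubic term orients the kernel of $Q_\eta$. By compactness, there is $\varepsilon>0$ such that if $|\eta|=1$ and $|\lambda_j(\eta)|\le\varepsilon$, then $\lambda_j(\eta)$ is a simple eigenvalue with a unique unit eigenvector $v_j(\eta)$ satisfying $C_\eta(v_j)>0$. This vector is continuous in $\eta$, and $v_j(-\eta)=-v_{m+1-j}(\eta)$. Set $b_j=\max(\varepsilon-|\lambda_j|,0)$. Let $B$ be the matrix with columns $b_jv_j$, interpreted as zero when $b_j=0$, and define
\[ H(\eta)=\begin{pmatrix}Q_\eta&B\\B^t&-\operatorname{diag}(\lambda_1,\dots,\lambda_m)\end{pmatrix}. \]
This symmetric matrix is continuous in $\eta$. It is invertible, being conjugate to the direct sum of the blocks $\left(\begin{smallmatrix}\lambda_j&b_j\\b_j&-\lambda_j\end{smallmatrix}\right)$. Let $P$ be the involution of $\RR^{2m}$ which fixes the first $m$ coordinates and reverses the order of the last $m$. By \eqref{eq:eig},
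\[ H(-\eta)=-PH(\eta)P,\qquad \operatorname{tr}P=2\lceil m/2\rceil. \]

We finish with a device from \cite{ALP}. Extend $H$ to be positively homogeneous of degree one. For $\xi\in\RR^7$, let $J_\xi$ be the skew-symmetric $8\times8$ matrix of multiplication by the imaginary octonion $\xi$, and set $\widetilde H(\eta,\xi)=H(\eta)\otimes I+I\otimes J_\xi$. Then $\widetilde H^t\widetilde H=H^2\otimes I+|\xi|^2I$, so $\widetilde H$ is invertible on $S^{k+6}$. Also $\widetilde H(-p)=-T\widetilde H(p)T$, where $T=P\otimes I$.

Let $W$ be the bundle over $\RP^{k+6}$ obtained from $S^{k+6}\times\RR^{16m}$ by identifying $(p,x)$ with $(-p,Tx)$. It is a sum of $a$ trivial line bundles and $b$ copies of $L$, where $a-b=\operatorname{tr}T=16\lceil m/2\rceil$. Since $\widetilde H$ defines an isomorphism $W\cong W\otimes L$, we have $(a-b)(1-L)=0$. Hence
\[ k+7\le\rho(16\lceil m/2\rceil)=\rho(\lceil m/2\rceil)+8.\qedhere \]
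\end{proof}

For the next proposition we also need the integrality theorem of Atiyah, Hirzebruch and Mayer \cite{AH,Mayer}. Let $X$ be a closed oriented manifold of even dimension, and let $V$ be an oriented real bundle over $X$ of rank $2l$ or $2l+1$, with $w_2(V)=w_2(X)$ and total Pontryagin class $\prod(1+y_i^2)$. Then
\begin{equation}\label{eq:mayer}
2^l\int_X\widehat A(X)\prod\nolimits_i\cosh(y_i/2)\in\mathbf Z.
\end{equation}

\begin{prop}\label{prop:simple}
Let $m\ge2$, and define $\nu$ as in Theorem \ref{thm:codim}. If $f_\eta$ is simple for all $\eta\ne0$, then $k\le2\nu+6$.
\end{prop}
\begin{proof}
We only use that $\ker Q_\eta$ has dimension at most two, and that $C_\eta$ does not vanish identically on it when the dimension is two.

\emph{The case $m=2p-1$.} By \eqref{eq:eig}, the function $\lambda_p+i(\lambda_{p-1}+\lambda_{p+1})$ is odd, so it is a section of the complexification of $L$ over $\RP^{k-1}$. On its zero set $Z$, the kernel of $Q_\eta$ is a line bundle $\mathcal K$. Viewed as a map from $\RR^m$ to $\RR^m\otimes L$ over $Z$, the matrix $Q_\eta$ has kernel $\mathcal K$ and cokernel $\mathcal K\otimes L$. Thus $(m-\mathcal K)(1-L)=0$ in $K(Z)$. Multiplying by $m+\mathcal K$, we see that $(m^2-1)(1-L)$ vanishes on $Z$, and hence on a closed neighborhood of $Z$. The class $1-L$ vanishes on any closed set disjoint from $Z$. So the product of the two classes, which is $2(m^2-1)(1-L)$, vanishes on $\RP^{k-1}$. Since $m^2-1$ is an odd multiple of $2^{\nu+1}$, we get $\lfloor(k-1)/2\rfloor\le\nu+2$.

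\emph{The case of even $m$.} Let $X$ be the Grassmannian of oriented planes $\Pi\subset\RR^m$, which is a quadric in $\mathbf{CP}^{m-1}$. Let $\mathcal H$ be its hyperplane bundle and $x=c_1(\mathcal H)$. Then $TX\oplus\mathbf C\oplus\mathcal H^{\otimes2}\cong m\mathcal H$ and $\int_Xx^{m-2}=2$. The real bundle with fibers $\operatorname{Hom}(\Pi,\RR^m)\oplus\operatorname{Sym}^3\Pi^*$ is isomorphic to $(m+1)\mathcal H\oplus\mathcal H^{\otimes3}$. It has the sections
\[ (Q_\eta|_\Pi+tJ_\Pi,\ C_\eta|_\Pi),\qquad(\eta,t)\in\RR^{k+1}, \]
where $J_\Pi$ is rotation by a right angle in $\Pi$. If such a section vanishes at $\Pi$, then $t=0$, because $Q_\eta$ is symmetric and $J_\Pi$ is skew. Then $\Pi\subset\ker Q_\eta$ and $C_\eta|_\Pi=0$, so $\eta=0$. The bundle therefore splits as $V\oplus\RR^{k+1}$, where $V$ has rank $2m+3-k$ and $w_2(V)=w_2(X)=0$.

Substituting $u=\tanh(x/2)$, we find that the integral in \eqref{eq:mayer} is
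\begin{align*}
&\int_X\Big(\frac{x/2}{\sinh(x/2)}\Big)^m\,\frac{\sinh x}{x}\,\cosh^{m+1}(x/2)\cosh(3x/2)\\
&\qquad=2^{3-m}\operatorname*{Res}_{u=0}\frac{1+3u^2}{u^{m-1}(1-u^2)^4}=\frac{m(m+2)(2m-1)}{3\cdot2^m}.
\end{align*}
Since $m(m+2)$ is an odd multiple of $2^{\nu+1}$, \eqref{eq:mayer} forces $\lfloor(2m+3-k)/2\rfloor\ge m-\nu-1$. Thus $k\le2\nu+5$.
\end{proof}

By Theorem \ref{thm:ADE}, a manifold with $\fdim(M)>m-1/2$ has a point at which Proposition \ref{prop:A2} applies, and one with $\fdim(M)>m-1$ has a point at which Proposition \ref{prop:simple} applies. Together with Proposition \ref{prop:examples} and the inequality $\rho(2^{\nu-1})\ge2\nu-2$, this proves Theorem \ref{thm:codim}.

\section{The Fourier Dimensions of Manifolds of Dimension Three}

The proof of Theorem \ref{thm:interval} uses the mechanism behind Varchenko's example of an unstable oscillatory integral \cite{Varchenko}. On $\RR^3$, the phase $(|x|^2-\tau)^2$ gives decay $\lambda^{-3/4}$ when $\tau=0$, but only $\lambda^{-1/2}$ when $\tau>0$. We build a manifold on which this transition can be triggered at any point, while all its other phases are well behaved.

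Let $\mathcal P$ be the span of the products of three of the polynomials $1,x_1,x_2,x_3,|x|^2$. This space is translation invariant and has dimension $30$. It is the direct sum of the polynomials of degree at most three, $|x|^2$ times the quadratic forms, $|x|^4$ times the linear forms, and the multiples of $|x|^6$. It is also spanned by the functions $|x|^{2i}Y$, with $Y$ a harmonic form and $i+\deg Y\le3$. Each of these is a non-zero multiple of some $Y(\partial)\Delta^j|x|^6$, so the translates of $|x|^6$ span $\mathcal P$. Given polynomials $b=(b_0,\dots,b_3)$, put
\[ \mathcal LU=\Delta U+b_0U+\sum\nolimits_{i=1}^3b_i\partial_iU. \]

\begin{lemma}\label{lem:generic}
One can choose $b$ so that for each non-zero $U\in\mathcal P$, the polynomial $F=\mathcal LU$ has the following properties.
\begin{enumerate}
\item[(i)] For $j\in\{2,3\}$, the set $\{x:\ord_xF\ge j\}$ has dimension at most $3-j$.
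\item[(ii)] The restriction of $F$ to some plane through $0$ has, at $0$, either order at most two or $\beta\ge1/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
We show that almost every $b$ of a fixed large degree works. Write $o=\ord_xU$. If the leading form of $U$ at $x$ is not harmonic, then its Laplacian is the leading form of $F$, and $\ord_xF=o-2$. This is always the case when $o\ge4$, since the leading form is then divisible by $|\cdot|^2$.

\emph{Property (i).} Fix $U$. We claim that the condition $\ord_xF\ge j$ has codimension at least $j$ among pairs consisting of a point $x$ and a $2$-jet of $b$ at $x$. Where $o\le1$, it imposes at least four independent conditions on the jet. Partition $\{o\ge2\}$ into finitely many smooth surfaces, curves and points on which $o$ is constant. On a surface, the leading form of $U$ is a multiple of a power of a linear form, so $o\le3$ and $\ord_xF\le1$. The curves and points have codimension two and three, so it remains to treat $j=3$ on a curve. There $o\le4$, because $o\ge5$ at $x_0$ implies that $|x-x_0|^4$ divides $U$. If $o=4$, then $\ord_xF=2$. If $o\in\{2,3\}$, then $\nabla U$ has a non-zero $2$-jet, which gives one further condition on $b$. This proves the claim.

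The $2$-jets of $b$ at $30$ distinct points can be prescribed independently, and $U$ matters only up to scaling. So for almost every $b$, the set of $([U],x^1,\dots,x^{30})$, with the $x^i$ distinct and $\ord_{x^i}F\ge j$, has dimension at most $29+30(3-j)$. This is less than $30(4-j)$, which proves (i).

\emph{Property (ii).} We first describe the germs at $0$ for which (ii) fails. Suppose $\ord F\ge4$. Unless the quartic part of $F$ has the form $l^3l'$ for linear forms $l,l'$, possibly zero, its restriction to a generic plane has no root of multiplicity above two. Lemma \ref{lem:principal} then gives $\beta\ge1/2$. So the exceptional $4$-jets lie in a set $\mathcal B_4$ of dimension $5$, and hence of codimension $30$.

Suppose $\ord F=3$, and choose linear coordinates $(x_1,x')$ with $\partial_1^3F(0)\ne0$. By Weierstrass preparation,
\[ F=e(x)\big(y^3+p(x')y+q(x')\big),\qquad y=x_1-\gamma(x'), \]
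where $e(0)\ne0$ and $\gamma(0)=0$. Let $\kappa=\min(\frac32\ord p,\ord q)$. If $\kappa\le6$, restrict $x'$ to a generic line and use the weight $(1/3,1/\kappa)$. The principal part is a cubic in $y$ with no quadratic term which is not a multiple of $y^3$, so it has no triple zero away from the origin. Again Lemma \ref{lem:principal} gives $\beta\ge1/2$. So if (ii) fails, then $\ord p\ge5$ and $\ord q\ge7$. In particular the leading form of $F$ is a cube, so we may take $(x_1,x')$ to be a permutation of the original coordinates. The $6$-jet of $F$ is determined by the $3$-jet of $e$, the $4$-jet of $\gamma$, and the quintic part of $p$. It therefore lies in a semialgebraic set $\mathcal B_6$ of dimension at most $20+14+6=40$, and hence of codimension at least $84-40=44$.

Fix $U$, and let $c_j$ be the codimension of the image of the ideal $(U,\nabla U)$ in the space of $j$-jets at $0$. As $b$ varies, the $j$-jet of $F$ fills an affine subspace of codimension $c_j$. So the sets of $b$ for which $F$ has its jet in $\mathcal B_4$ or in $\mathcal B_6$ have codimension at least $30-c_4$ and $44-c_6$ respectively. We compare these numbers with the number of parameters in $[U]$, writing $o=\ord_0U$.
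\begin{itemize}
\item If $o\le1$, then $c_4=c_6=0$, and there are $29<30$ parameters.
\item If the leading form of $U$ is not harmonic, then either $\ord F\le2$, or the leading form of $F$ is $|x|^2l$ or a multiple of $|x|^4$. So (ii) holds for every $b$.
\item If $o=2$ and the leading form is harmonic, then it has rank at least two, so $c_j\le j+1$. There are $24<30-5$ parameters.
\item If $o=3$ and the leading form is harmonic, then it has no repeated factor, since no non-zero real form $l^2l'$ is harmonic. So the ideal contains two elements with coprime quadratic leading forms, and $c_6\le1+3+5\cdot4=24$. There are $16<44-24$ parameters, so $\mathcal B_6$ is avoided.
\end{itemize}
It remains to avoid $\mathcal B_4$ in the last case. Consider the linear map taking $U=U_3+U_4+U_5\in\mathcal P$, with $U_i$ homogeneous of degree $i$, to the $3$-jet of $\mathcal LU$; a term of degree six would not affect this jet. For $b=(1,0,0,0)$, the jet is $\Delta U_3+\Delta U_4+(\Delta U_5+U_3)$. If it vanishes, then $U_4=0$, and $U_3=-\Delta U_5$ is both harmonic and divisible by $|x|^2$, so $U=0$. The map is thus injective for one $b$, and hence for almost every $b$. For such $b$, $o=3$ implies $\ord F\le3$.
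\end{proof}

Fix such a $b$, and a Euclidean norm on $\mathcal P$.

\begin{lemma}\label{lem:sublevel}
There are $s_1\in(1,2)$ and a cube $I$ centered at $0$ such that $|\{x\in I:|\mathcal LU(x)|\le\delta\}|\lesssim\delta^{s_1/2}$, uniformly for $\|U\|=1$.
\end{lemma}
\begin{proof}
By compactness, it suffices to treat $F=\mathcal LU$ for $U$ near a given unit vector $U_0$, and $\delta$ small. Choose linear coordinates in which the plane given by (ii) for $U_0$ is $\{x_3=0\}$. Define
\[ Z_j(t)=\{x\in[-1,1]^3:|\partial^\alpha F(x)|\le t\text{ for all }|\alpha|\le j\}. \]
We claim there is $\kappa\in(0,1]$ such that, uniformly in $U$, the projection of $Z_2(t)$ to the $x_3$-axis has length $O(t^\kappa)$, and the projection of $Z_1(t)$ along each of the directions $e_i$ and $e_i+e_j$ has area $O(t^\kappa)$. For one of these projections, let $r(t)$ be the supremum, over $\|U\|=1$, of the radii of balls it contains. By (i), the projection of $Z_j(0)$ has empty interior for each $U$, so compactness gives $r(t)\to0$ as $t\to0$. Since $r$ is semialgebraic, $r(t)\lesssim t^\kappa$ for some $\kappa>0$. The projection lies within distance $r(t)$ of its boundary, which is contained in an algebraic hypersurface of bounded degree. Its measure is therefore $O(r(t))$ by \cite{Wongkew}, which proves the claim.

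Split $\{|F|\le\delta\}$ into three parts. Outside $Z_1(\delta^{1/4})$, some first derivative exceeds $\delta^{1/4}$, and integration along lines gives measure $O(\delta^{3/4})$.

On $Z_1(\delta^{1/4})\setminus Z_2(\delta^{\kappa/4})$, we have $|\partial_e^2F|\gtrsim\delta^{\kappa/4}$ for one of the directions $e$ above. Each line parallel to $e$ meets the corresponding set in length $O(\delta^{1/2-\kappa/8})$, and the lines meeting it fill an area $O(\delta^{\kappa/4})$. So this part has measure $O(\delta^{1/2+\kappa/8})$.

Finally, by (ii), the restriction of $\mathcal LU_0$ to $\{x_3=0\}$ either has order at most one, or has a critical point with $\sigma\ge1$. By Lemma \ref{lem:stable} and \eqref{eq:esseen}, if $I$ is small and $U$ is close to $U_0$, each plane on which $x_3$ is constant meets $I\cap\{|F|\le\delta\}$ in area $O(\delta^{1/2-\kappa^2/8})$. The values of $x_3$ on $Z_2(\delta^{\kappa/4})$ have measure $O(\delta^{\kappa^2/4})$. So the last part has measure $O(\delta^{1/2+\kappa^2/8})$.
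\end{proof}

To prescribe the Fourier dimension exactly, we remove periodic gaps at a sparse sequence of scales, in the spirit of Kaufman \cite{Kaufman}.

\begin{lemma}\label{lem:subset}
Let $\mu_0$ be a compactly supported probability measure with decay $s_1<2$. For each $s\in(0,s_1)$, the support of $\mu_0$ contains a compact set $E$ with $\fdim(E)=s$.
\end{lemma}
\begin{proof}
Fix a smooth $\chi$ with $\mathbf 1_{[-1,1]}\le\chi\le\mathbf 1_{[-2,2]}$. For large $T$, put $\varepsilon=T^{-s/2}$ and $R=\varepsilon T$, and define
\[ \psi_T(z)=\sum_{n\in\mathbf Z}\chi(T(z_1-n/R))=\sum_{n\in\mathbf Z}\varepsilon\widehat\chi(\varepsilon n)e^{2\pi inRz_1}. \]
Let $\mu$ have decay $t\in(s,2)$. Then
\begin{equation}\label{eq:periodic}
\widehat{\psi_T\mu}(\zeta)=\sum\nolimits_n\varepsilon\widehat\chi(\varepsilon n)\,\widehat\mu(\zeta-nRe_1).
\end{equation}
Let $n_0$ be an integer nearest to $\zeta_1/R$. The term $n=n_0$ is $O(T^{-s/2})$, and the other terms total
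\begin{equation}\label{eq:others}
O\Big(\sum\nolimits_{n\ne n_0}\varepsilon\langle\varepsilon n\rangle^{-2}(R|n-n_0|)^{-t/2}\Big)=O(T^{-t/2}).
\end{equation}
If $|\zeta|\ge T$, the terms with $|n|R\le|\zeta|/2$ total $O(|\zeta|^{-t/2})$, while for the remaining terms the decay of $\widehat\chi$ improves the preceding bounds by a factor $T/|\zeta|$. Hence $|\widehat{\psi_T\mu}(\zeta)|\lesssim_\mu(T+|\zeta|)^{-s/2}$.

Define $\mu_j=(1-\psi_{T_j})\mu_{j-1}$. Each $\mu_j$ has decay $s_1$, so we may choose $T_j\to\infty$ inductively such that $|\widehat\mu_j-\widehat\mu_{j-1}|\le4^{-j}\langle\zeta\rangle^{1/j-s/2}$. The limit measure is non-zero and has decay $s'$ for every $s'<s$. It is carried by
\[ E=\{z\in\operatorname{supp}\mu_0:\operatorname{dist}(z_1,R_j^{-1}\mathbf Z)\ge1/T_j\text{ for all }j\}. \]
Conversely, suppose a measure $\mu$ on $E$ has decay $t\in(s,2)$. Use \eqref{eq:periodic} with $\zeta=0$, $T=T_j$, and $\chi(2\,\cdot)$ in place of $\chi$. The left side vanishes, so \eqref{eq:others} gives $T_j^{-s/2}\lesssim T_j^{-t/2}$, which is impossible for large $j$.
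\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:interval}]
Our ambient space will be a hyperplane in $\mathcal P$, whose elements we now regard as polynomials in a variable $a\in\RR^3$. For $(x,\tau,t)\in\RR^3\times\RR\times\RR$, define $\Psi(x,\tau,t)\in\mathcal P$ to be
\[ (|x-a|^2-\tau)^2\Big(42+b_0(x)|x-a|^2+6\sum\nolimits_{i=1}^3b_i(x)(x_i-a_i)+ta_1\Big). \]
For a linear functional $\Lambda$ on $\mathcal P$, let $U_\Lambda(x)=\Lambda(|x-\cdot|^6)$. Since the translates of $|a|^6$ span $\mathcal P$, the map $\Lambda\mapsto U_\Lambda$ is an isomorphism from $\mathcal P^*$ to $\mathcal P$. Differentiation shows that
\begin{equation}\label{eq:dual}
\Lambda(\Psi(x,0,0))=\mathcal LU_\Lambda(x).
\end{equation}
Choose $\Lambda_0$ with $\Lambda_0(\Psi(0))=1$, and let $\Phi=\Psi/\Lambda_0(\Psi)$. This map takes values in the hyperplane $\{\Lambda_0=1\}$, which we identify with $\RR^{29}$. At the origin, the polynomials $\partial_\tau\Psi$, $\partial_{x_i}\Psi$, $\Psi$ and $\partial_t\Psi$ have lowest order terms which are non-zero multiples of $|a|^2$, $a_i|a|^2$, $|a|^4$ and $a_1|a|^4$. They are thus linearly independent, and $\Phi$ embeds a neighborhood $\Omega$ of the origin.

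\emph{The part $\tau=t=0$ carries a measure with decay $s_1$.} Let $\mu_0$ be the image under $\Phi(\cdot,0,0)$ of normalized Lebesgue measure on a small cube $I$ as in Lemma \ref{lem:sublevel}. An affine function on $\RR^{29}$ with unit gradient is the restriction of some $\Lambda$ with $\|U_\Lambda\|\gtrsim1$. By \eqref{eq:dual} and Lemma \ref{lem:sublevel}, every slab of width $\delta$ has $\mu_0$-measure $O(\delta^{s_1/2})$. The stationary set theorem of Basu, Guo, Zhang and Zorin-Kranich \cite[Theorem 1.1]{BGZZ} states that for bounded semialgebraic $\phi$ of bounded complexity,
\[ \Big|\int_Ie^{2\pi i\phi(x)}\,dx\Big|\lesssim\sup_{c\in\RR}|\{x\in I:c\le\phi(x)\le c+1\}|. \]
Taking $\phi=-\zeta\cdot\Phi(\cdot,0,0)$, we conclude that $\mu_0$ has decay $s_1$.

\emph{The part $\tau>0$ is null for every measure with decay greater than one.} Let $X_+=\Phi(\Omega\cap\{\tau>0\})$. Each $z\in X_+$ is a polynomial vanishing to second order on the sphere $|a-x|^2=\tau$. Fix $z_0\in X_+$ and a point $a_0$ on its sphere. The affine functions $A_a(z)=z(a)$ are non-constant for $a$ near $a_0$, since $A_{a_0}$ vanishes at $z_0$ but not identically. Let $\mu$ have decay greater than one. By Lemma \ref{lem:average} with $r=0$, the function $|z(a)|^{-1/2}$ is integrable against $d\mu(z)\,da$ on a product neighborhood of $(z_0,a_0)$. For every $z\in X_+$ close enough to $z_0$, the sphere of $z$ meets the second factor of this neighborhood, and so the integral in $a$ diverges. Hence $\mu(X_+)=0$.

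Now let $1<s<s_1$, and let $E$ be given by Lemma \ref{lem:subset}. Its preimage $E_0\subset I$ has empty interior, since otherwise a localization of $\mu_0$ would give $\fdim(E)\ge s_1$. Choose a small smooth function $\varphi\ge0$ on $\RR^3$ vanishing exactly on $E_0$, and set
\[ M_3=\{\Phi(x,\varphi(x),0)\},\qquad M_4=\{\Phi(x,\varphi(x)+t^2,t)\}, \]
where $x$ ranges over a neighborhood of $I$ and $t$ is small. These are smooth manifolds of dimension three and four. Each contains $E$ as a nowhere dense subset, and is contained in $E\cup X_+$. Any measure on them with decay greater than one is therefore carried by $E$. So their Fourier dimension is $s$, and no smooth density on them has decay greater than one.

For $m\ge5$, take $M=M_3\times S^{m-3}$. Surface measure on the sphere has decay $m-3>s$, so product measures give $\fdim(M)\ge s$. Projection to the first factor preserves decay and takes smooth densities to smooth densities, which gives both upper bounds.
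\end{proof}

\begin{remark}
Taking $\varphi=0$ in the definition of $M_4$ gives a real analytic four-dimensional manifold with $\sdim\le1<\fdim$. Every measure on it with decay greater than one is carried by the hypersurface $t=0$, and so is singular.
\end{remark}

\end{document}
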